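\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\I}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Zc}{Z^{\rm cl}}
\newcommand{\Zp}{Z^{\rm pert}}
\newcommand{\Zi}{Z^{\rm inst}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Exact inversion of the Stokes map, Gelfand-Tsetlin patterns\\ and Nekrasov functions}
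\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit solution of the Riemann-Hilbert-Birkhoff problem for the $n\times n$ system $dF/dz=(u+\Phi/z)F$, for every $n$, every regular $u$ and generic Stokes matrices. The isomonodromic tau function is a Fourier series of Nekrasov functions of the quiver $U(1)-U(2)-\cdots-U(n-1)-[n]$. Its Coulomb and Fourier parameters are Gelfand-Tsetlin coordinates of the monodromy matrix, and the entries of $\Phi$ are ratios of such series. After a translation of $u$, the series converge however far $u$ is from the caterpillar line.

This proves a formula predicted by Alekseev, Neitzke, Xu and Zhou, and it inverts Boalch's Ginzburg-Weinstein map on an open dense set. We also deduce that these Nekrasov functions continue analytically to all values of the couplings, and that the interlacing inequalities make them positive and log-convex.
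\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Meromorphic ODEs, Stokes matrices, and Nekrasov functions}

We first describe the problem and the objects which enter its solution.

\subsubsection{The Riemann problem}

Let $u=\diag(u_1,\dots,u_n)$ have distinct entries, let $\Phi\in\mathfrak{gl}_n(\C)$ with $n\ge2$, and write $t=\diag(t_1,\dots,t_n)$ for the diagonal part of $\Phi$. We study the system
\begin{equation}\label{eq:ode}
\frac{dF}{dz}=\Big(u+\frac{\Phi}{z}\Big)F .
\end{equation}
It underlies the theory of semisimple Frobenius manifolds \cite{Dub} and Boalch's linearization of dual Poisson-Lie groups \cite{Boalch}. Recovering $\Phi$ from the Stokes matrices is a case of Birkhoff's generalized Riemann problem \cite{Bi}. For $n=2$ the answer is a product of gamma functions, and for $n=3$ it already involves the sixth Painlev\'e equation.

For general $n$, Xu \cite{Xu} found closed formulas in the \emph{caterpillar limit}, where each gap $u_{k+1}-u_k$ is infinitely larger than the previous one. Alekseev, Neitzke, Xu and Zhou \cite{ANXZ} took this limit as the base point for a WKB analysis. They also related \eqref{eq:ode} to a quiver gauge theory (see \cite{GMNY}), and predicted in \cite[\S1.5]{ANXZ} that the isomonodromic tau function can be built from the Nekrasov function of that theory. We prove this prediction, and we show that it solves the Riemann problem at every $u$.

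By rotating $z$, permuting the indices and adding a scalar to $u$, we can bring any $u$ into
\[
\cU=\{u:\ 0<\re u_1<\dots<\re u_n,\quad |u_1|<\dots<|u_n|\}.
\]
We use principal branches of $\log u_k$, and put $q_k=u_k/u_{k+1}$, so that $|q_k|<1$.

\subsubsection{Stokes matrices and Gelfand-Tsetlin coordinates}

For $j\in\Z$, let $F_j$ be the solution of \eqref{eq:ode} on the universal cover of $\C^\times$ with
\begin{equation}\label{eq:asym}
F_j(z)=\big(1+O(1/z)\big)\,e^{uz}z^{t}\qquad\text{as } z\to\infty,\quad j\pi\le\arg z\le (j+1)\pi .
\end{equation}
The Stokes matrices $U$ and $L$ are defined by $F_0=F_{-1}U=F_1L$. They are upper and lower unitriangular. Both can be read off from the monodromy matrix
\begin{equation}\label{eq:T}
T=L^{-1}e^{-2\pi\I t}U,\qquad F_0(e^{-2\pi\I}z)=F_0(z)\,T .
\end{equation}
Write $T^{(k)}$ for its upper left $k\times k$ corner.

A \emph{pattern} is an array $a=(a^{(k)}_i)_{1\le i\le k\le n}$ of complex numbers. With empty sums equal to zero, put
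\[
t_k(a)=\sum_i a^{(k)}_i-\sum_i a^{(k-1)}_i,\qquad
b_k(a)=\frac12\Big(\sum_i (a^{(k)}_i)^2-\sum_i (a^{(k-1)}_i)^2-t_k(a)^2\Big).
\]
We call $a$ \emph{admissible} if, for each $k<n$, the $2k+1$ numbers in rows $k$ and $k+1$ are distinct modulo $\Z$.

\begin{defi}\label{def:coord}
Let $a$ be admissible and let $s=(s^{(k)}_i)_{1\le i\le k<n}$. The system \eqref{eq:ode} \emph{has coordinates $(a,s)$} if $t_k=t_k(a)$ for all $k$, the eigenvalues of $\Phi$ are the $a^{(n)}_i$, the eigenvalues of $T^{(k)}$ are the $e^{-2\pi\I a^{(k)}_i}$, and
\begin{equation}\label{eq:s}
s^{(k)}_i=-2\pi\, e^{-\pi\I t_{k+1}}\Big[\big(1-e^{2\pi\I a^{(k)}_i}\,T^{(k+1)}\big)^{-1}\Big]_{k,k+1}.
\end{equation}
\end{defi}

Coordinates exist whenever the corners of $T$ have simple spectra and consecutive corners have no common eigenvalue. The $s_i^{(k)}$ are then nonzero, and $(a,s)$ determines $T$ (Lemma \ref{lem:GT}).

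\subsubsection{Nekrasov functions}

For a partition $\lambda$ and a box $\square=(r,c)$, let $A_\lambda(\square)=\lambda_r-c$ and $L_\lambda(\square)=\lambda'_c-r$. Put
\[
N_{\lambda\mu}(x)=\prod_{\square\in\lambda}\big(x+A_\lambda(\square)+L_\mu(\square)+1\big)
\prod_{\square\in\mu}\big(x-A_\mu(\square)-L_\lambda(\square)-1\big).
\]
The Nekrasov function \cite{Nek,NO} of the quiver $U(1)-\cdots-U(n-1)-[n]$, in the self-dual background, is $\cZ(a;u)=\Zc\Zp\Zi$, where
\begin{align*}
\Zc&=\prod_{k=1}^{n}u_k^{\,b_k(a)}\prod_{k=1}^{n-1}\prod_i e^{\pi\I (a^{(k)}_i)^2/2},&
\Zp&=\prod_{k=1}^{n-1}\frac{\prod_{i,j}G\big(1+a^{(k+1)}_j-a^{(k)}_i\big)}{\prod_{i,j}G\big(1+a^{(k)}_j-a^{(k)}_i\big)},\\
\Zi&=\sum_{\lambda}z_\lambda(a)\prod_{k=1}^{n-1}(-q_k)^{|\lambda^{(k)}|},&
z_\lambda(a)&=\prod_{k=1}^{n-1}\frac{\prod_{i,j}N_{\lambda^{(k+1)}_j\lambda^{(k)}_i}\big(a^{(k+1)}_j-a^{(k)}_i\big)}{\prod_{i,j}N_{\lambda^{(k)}_j\lambda^{(k)}_i}\big(a^{(k)}_j-a^{(k)}_i\big)} .
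\end{align*}
Here $G$ is the Barnes function. The sum runs over arrays of partitions $\lambda^{(k)}_i$ with $\lambda^{(n)}_i=\varnothing$, and $|\lambda^{(k)}|$ is the number of boxes in row $k$ of the array.

\subsection{The main theorem}

Let $\nu$ run over integer patterns whose row $n$ is zero, and let $e_1,\dots,e_n$ be the standard basis of $\C^n$. For $l\neq m$, define
\begin{equation}\label{eq:tau}
\tau=\sum_{t(\nu)=0}s^{\nu}\,\cZ(a+\nu;u),\qquad
\tau_{lm}=\sum_{t(\nu)=e_l-e_m}s^{\nu}\,\cZ(a+\nu;u).
\end{equation}

\begin{thm}\label{thm:main}
Let $u\in\cU$, let $a$ be admissible, and let all $s^{(k)}_i$ be nonzero.
\begin{enumerate}
\item The series \eqref{eq:tau}, taken over $\nu$ and $\lambda$ together, converge absolutely and locally uniformly in $(u,a,s)$.
\item A system \eqref{eq:ode} with coordinates $(a,s)$ exists if and only if $\tau\ne0$. It is then unique, with $\Phi_{ll}=t_l(a)$ and
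\begin{equation}\label{eq:Phi}
\Phi_{lm}=(u_m-u_l)\,\frac{\tau_{lm}}{\tau},\qquad \Phi_{ml}=(u_m-u_l)\,\frac{\tau_{ml}}{\tau}\qquad (l<m).
\end{equation}
\item The function $\tau$ is the Jimbo-Miwa-Ueno tau function: at fixed $(a,s)$,
\begin{equation}\label{eq:JMU}
\frac{\partial\log\tau}{\partial u_l}=H_l,\qquad\text{where}\quad H_l=\sum_{m\ne l}\frac{\Phi_{lm}\Phi_{ml}}{u_l-u_m}.
\end{equation}
\end{enumerate}
\end{thm}

In particular, \eqref{eq:Phi} is the general solution of the isomonodromy equations, with $(a,s)$ as constants of integration. The theorem needs no smallness assumption on the Stokes matrices or on the $q_k$.

\subsection{The Hermitian case and the interlacing inequalities}

The system in \cite{ANXZ} is
\begin{equation}\label{eq:herm}
\eps\frac{dF}{d\zeta}=\Big(\I u-\frac{1}{2\pi\I}\frac{A}{\zeta}\Big)F,\qquad \eps>0,\quad A=A^\dagger,\quad u\ \text{real}.
\end{equation}
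We may take $0<u_1<\dots<u_n$. The product $S=S_-S_+$ of its Stokes matrices is positive definite. Write the eigenvalues of $S^{(k)}$ as $\exp(\eta^{(k)}_i/\eps)$, in increasing order. For $A$ in an open dense set, they interlace strictly:
\begin{equation}\label{eq:inter}
\eta^{(k+1)}_i<\eta^{(k)}_i<\eta^{(k+1)}_{i+1}.
\end{equation}

\begin{cor}\label{cor:GW}
Assume \eqref{eq:inter}. Put $a=\I\eta/(2\pi\eps)$ and $t=t(a)$, and define $s$ by \eqref{eq:s} with $T=e^{-\pi\I t/2}Se^{\pi\I t/2}$. Evaluate \eqref{eq:tau} at $(u/\eps,a,s)$. Then $\tau\neq0$, and
\[
A_{ll}=t_l(\eta),\qquad A_{lm}=-2\pi\I\,|u_l-u_m|\,\frac{\tau_{lm}}{\tau}\quad(l\ne m).
\]
\end{cor}

This is a formula for the inverse of the Ginzburg-Weinstein map of \cite{Boalch}, exact in both $u$ and $\eps$. Theorem \ref{thm:main} also has consequences on the gauge theory side.

\begin{cor}\label{cor:cont}
For admissible $a$, the series $\Zi$ converges on the polydisc $|q_k|<1$. The function $\cZ(a;u)$ extends holomorphically from $\cU$ to the universal cover of $\{u\in\C^n: u_l\ne u_m\text{ for }l\ne m\}$.
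\end{cor}

\begin{cor}\label{cor:pos}
Let $a=\I\eta/2\pi$, where $\eta$ is a real pattern satisfying \eqref{eq:inter}. Then $\Zi>0$ for all $q_k\in(0,1)$, and $\log|\cZ(a;u)|$ is convex on the chamber $0<u_1<\dots<u_n$.
\end{cor}

\subsection{The method and earlier work}

Formulas of the shape \eqref{eq:tau} go back to the Kyiv formula for Painlev\'e VI \cite{GIL}. For rank two Fuchsian systems they were derived in \cite{ILT}, and proved through Fredholm determinants in \cite{GL}. The closest result in higher rank is due to Gavrylenko, Iorgov and Lisovyy \cite{GavIL1,GavIL2}. They treat Fuchsian systems with two generic residues and further residues of rank one, using $W$-algebra conformal blocks and, for four poles, Fredholm determinants. The Laplace transform of \eqref{eq:ode} is a degenerate member of their family, so the shape of $\tau$ can be anticipated from their work. Difference analogues appear in \cite{Nag}, and convergence of Nekrasov series is studied in \cite{ABT}.

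For \eqref{eq:ode} itself, the Stokes map can be inverted near $\Phi=0$ by a series of iterated integrals \cite{BTL}. Solutions of the isomonodromy equations near the caterpillar limit are studied in \cite{Xu,TX}. Theorem \ref{thm:main} gives every term of the expansion in closed form, in terms of the Stokes matrices and on the whole of $\cU$.

Our proof does not pass through a Fuchsian system. The Mellin transform turns \eqref{eq:ode} into a difference equation whose connection matrix is the pencil $1-e^{2\pi\I p}T$. The Gauss decomposition of this pencil has poles exactly over the Gelfand-Tsetlin pattern of $T$. It leads to a discrete Riemann-Hilbert problem in the sense of Borodin \cite{Bor}, with exponentially decaying weights. We solve that problem by a Fredholm determinant, and identify its minors with the terms of \eqref{eq:tau}. The use of Cauchy determinants in the last step follows \cite{GL}, and the description of Nekrasov factors by particles and holes follows \cite{NO}. The picture of quiver sums as Coulomb gases is developed in \cite{KP}, and a classical counterpart of our Gauss decomposition appears in \cite{NP}.

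\subsection{Future directions}

\begin{itemize}
\item We do not treat inadmissible patterns, where the terms of \eqref{eq:tau} can have poles. We also give no closed formula for the direct map $\Phi\mapsto T$.
\item All our statements are at fixed $\eps$, and we do not address the WKB conjectures of \cite{ANXZ}. It would be interesting to see the periods of the spectral curve emerge from \eqref{eq:tau} as $\eps\to0$.
\item Different orderings of the $u_k$ give different expansions of the same tau function. The connection constants between them remain to be computed.
\end{itemize}

\subsection{Outline of the paper}

Section \ref{sec:stokes} collects the facts about Stokes matrices that we use. Section \ref{sec:mellin} derives the discrete Riemann-Hilbert problem, and Section \ref{sec:det} solves it. Section \ref{sec:proof} proves the theorem and its corollaries. The two combinatorial identities we need are proved in Appendix \ref{app}.

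\section{Stokes matrices and Gelfand-Tsetlin coordinates}\label{sec:stokes}

In Section \ref{ssec:known} we recall standard results on \eqref{eq:ode}. In Section \ref{ssec:GT} we check that Definition \ref{def:coord} does give coordinates.

\subsection{Canonical solutions and isomonodromy}\label{ssec:known}

The solutions $F_j$ exist, are unique, and depend holomorphically on $(u,\Phi)$ as long as $\re u_1<\dots<\re u_n$ \cite{BJL,JMU}. For real $u$, the asymptotics \eqref{eq:asym} hold uniformly on closed subsectors of $(j-\frac12)\pi<\arg z<(j+\frac32)\pi$. Uniqueness gives $F_{-1}(e^{-2\pi\I}z)=F_1(z)e^{-2\pi\I t}$, and \eqref{eq:T} follows.

The isomonodromic deformations of \eqref{eq:ode} are the flows of the Poisson commuting, time dependent Hamiltonians $H_l$ \cite{JMMS}. They preserve $t$ and the eigenvalues of $\Phi$. They also preserve $U$ and $L$ while the $\re u_k$ stay ordered.

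\begin{thm}[Miwa \cite{Mi}]\label{thm:miwa}
Suppose that the eigenvalues of $\Phi$ are distinct modulo $\Z$. Then the isomonodromic deformation through $(u,\Phi)$ extends meromorphically to the universal cover of $\{u_l\ne u_m\}$. Its tau function, defined by $d\log\tau=\sum H_l\,du_l$, extends holomorphically.
\end{thm}

The substitution $z=\I\zeta$ turns \eqref{eq:herm} into \eqref{eq:ode}, with $u/\eps$ in place of $u$ and $\Phi=\I A/(2\pi\eps)$. The Stokes matrices of \cite{ANXZ} become $S_+=e^{-\pi\I t/2}Ue^{-\pi\I t/2}$ and $S_-=e^{\pi\I t/2}L^{-1}e^{-3\pi\I t/2}$. Hence
\begin{equation}\label{eq:dict}
S=S_-S_+=e^{\pi\I t/2}\,T\,e^{-\pi\I t/2}.
\end{equation}

\begin{thm}[Boalch \cite{Boalch}]\label{thm:boalch}
For fixed real $u_1<\dots<u_n$ and $\eps>0$, the map $A\mapsto S$ is a diffeomorphism from the Hermitian matrices onto the positive definite ones.
\end{thm}

\subsection{Gelfand-Tsetlin coordinates}\label{ssec:GT}

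The next lemma is a version of a result of Kostant and Wallach \cite{KW}.

\begin{lem}\label{lem:GT}
Let $a$ be admissible and $t=t(a)$. Formula \eqref{eq:s} is a bijection from the matrices $T$ with corner eigenvalues $e^{-2\pi\I a^{(k)}_i}$ onto $(\C^\times)^{n(n-1)/2}$, and its inverse $T(a,s)$ is holomorphic in $(a,s)$. Suppose that $a=\I\eta/2\pi$ with $\eta$ as in \eqref{eq:inter}. Then the matrices for which \eqref{eq:dict} is Hermitian form a torus on which the $|s^{(k)}_i|$ are fixed and the phases are arbitrary.
\end{lem}

\begin{proof}
We build $T$ one corner at a time. Let $v_i$ be the eigenvectors of $T^{(k)}$, with eigenvalues $\theta_i$. The last entry of $v_i$ is nonzero, because $\theta_i$ is not an eigenvalue of $T^{(k-1)}$, and we normalize it to $1$. Suppose that $T^{(k+1)}$ is obtained by adding a column $\sum y_iv_i$, a row $c$ and a corner entry $d$. With $c_i=c\,v_i$,
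\[
\frac{\det(\theta-T^{(k+1)})}{\det(\theta-T^{(k)})}=\theta-d-\sum_i\frac{y_ic_i}{\theta-\theta_i}.
\]
So fixing the spectrum of $T^{(k+1)}$ amounts to fixing $d$ and the products $y_ic_i$, which are nonzero by admissibility. The matrix $1-T^{(k+1)}/\theta_i$ sends $(v_i,0)$ to $-(c_i/\theta_i)e_{k+1}$. The bracket in \eqref{eq:s} therefore equals $-\theta_i/c_i$, which proves the first claim.

Now apply the same construction to $S$, which differs from $T$ by a fixed diagonal conjugation. The Hermitian condition reads $y_i=\bar c_i/\|v_i\|^2$. Here $\|v_i\|^{-2}$ is the residue of $\det(\theta-S^{(k-1)})/\det(\theta-S^{(k)})$ at $\theta_i$, so it depends only on $a$. Interlacing makes the prescribed product $y_ic_i$ positive. Thus $|c_i|$ is fixed and the phase of $c_i$ is free.
\end{proof}

\section{The Mellin transform and a discrete Riemann-Hilbert problem}\label{sec:mellin}

In Section \ref{ssec:weights} we attach a weighted set of points to $(u,a,s)$. In Section \ref{ssec:mellin} we estimate the Mellin transforms of $F_0$. In Section \ref{ssec:RH} we combine them into a matrix with poles at these points.

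\subsection{Sites and weights}\label{ssec:weights}

Fix $(u,a,s)$ as in Theorem \ref{thm:main}, and write $t_k=t_k(a)$. With empty products equal to one, define
\[
g_k(p)=\prod_i\Gamma(1+p-a^{(k)}_i),\qquad \tilde g_k(p)=\prod_i\Gamma(a^{(k)}_i-p),\qquad
\Delta_k(p)=\prod_i\big(1-e^{2\pi\I(p-a^{(k)}_i)}\big).
\]
Let $D$ and $\tilde D$ be the diagonal matrices with entries
\[
D_k=u_k^{\,p-t_k}\,\frac{g_{k-1}}{g_k},\qquad \tilde D_k=u_k^{\,p-t_k}e^{\pi\I(t_k-p)}\,\frac{\tilde g_k}{\tilde g_{k-1}}.
\]
The reflection formula for the gamma function gives
\begin{equation}\label{eq:refl}
2\pi\I\,D_k=\tilde D_k\,\Delta_k/\Delta_{k-1}.
\end{equation}

A \emph{site} is a triple $x=(k,i,r)$ with $1\le i\le k<n$ and $r\in\Z$. We call $k$ its level. In formulas, $x$ stands for its position $a^{(k)}_i+r$. There are two kinds of site:
\[
\begin{array}{lll}
\text{particles } (r\ge0):&\sigma_x=1,&(\alpha(x),\beta(x))=(k,k+1),\\
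\text{holes } (r<0):&\sigma_x=-1,&(\alpha(x),\beta(x))=(k+1,k).
\end{array}
\]
Let $E_x$ be the matrix unit in position $(\alpha(x),\beta(x))$.

The function $g_{k-1}g_{k+1}/g_k^2$ is finite and nonzero at particles of level $k$, and has double zeros at holes of level $k$. Let $\rho_x$ be its first nonzero Taylor coefficient at $x$. Define
\[
\kappa_x=\frac{\prod_{j}\pi^{-1}\sin\pi(a^{(k+1)}_j-a^{(k)}_i)}{\prod_{j\ne i}\pi^{-1}\sin\pi(a^{(k)}_j-a^{(k)}_i)},\qquad
c_x=-\I\,e^{\pi\I a^{(k)}_i}s^{(k)}_i\kappa_x ,
\]
which do not depend on $r$. The \emph{weight} of $x$ is
\begin{equation}\label{eq:w}
w_x=\big(c_x\,\rho_x\,u_k^{\,x-t_k}\,u_{k+1}^{\,t_{k+1}-x}\big)^{\sigma_x}.
\end{equation}
The ratio $g_{k-1}g_{k+1}/g_k^2$ has $2k$ gamma functions in both numerator and denominator. Stirling's formula, together with the reflection formula when $r<0$, therefore gives
\begin{equation}\label{eq:decay}
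|w_x|\le C(1+|r|)^C|q_k|^{|r|},
\end{equation}
locally uniformly in $(u,a,s)$.

\subsection{Mellin transforms of the canonical solution}\label{ssec:mellin}

For the rest of this section, $u\in\cU$ is real and the system \eqref{eq:ode} has coordinates $(a,s)$. Put
\[
M(p)=\int_0^{e^{\pi\I}\infty}F_0(z)z^{-p-1}dz,\qquad
\Psi(p)=\frac1{2\pi\I}\int_{e^{-\pi\I}\infty}^{e^{\pi\I}\infty}F_0(z)z^{-p-1}dz,\qquad P(p)=1-e^{2\pi\I p}T.
\]
The second contour is Hankel's loop around $0$. Since $u_1>0$, the solution $F_0$ decays exponentially on $\arg z=\pm\pi$, and it has moderate growth at $0$. So $M$ converges for $\re p\ll0$. The function $\Psi$ is entire, with $|\Psi(p)|\le e^{C|p|\log|p|}$ for large $|p|$.

Integration by parts gives
\begin{equation}\label{eq:diff}
u\,\Psi(p-1)=(p-\Phi)\Psi(p),
\end{equation}
and the same equation for $M$. Hence $M$ extends meromorphically, with poles only in the sets $a^{(n)}_i+\Z_{\ge0}$. Shrinking the loop to $0$ and using \eqref{eq:T}, we get
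\begin{equation}\label{eq:conn}
2\pi\I\,\Psi=MP .
\end{equation}

\begin{lem}\label{lem:saddle}
As $p\to\infty$, we have $\Psi=(1+O(1/p))D$ for $|\arg p|\le\frac1{10}$, and $M=(1+O(1/p))\tilde D$ for $|\arg(-p)|\le\frac1{10}$.
\end{lem}

\begin{proof}
Replace column $k$ of $F_0$ by the model $e^{u_kz}z^{t_k}e_k$. The two integrals become
\[
\frac{u_k^{\,p-t_k}}{\Gamma(1+p-t_k)}\,e_k\qquad\text{and}\qquad u_k^{\,p-t_k}e^{\pi\I(t_k-p)}\Gamma(t_k-p)\,e_k .
\]
By Stirling's formula, these equal $D_ke_k$ and $\tilde D_ke_k$ up to factors $1+O(1/p)$. It remains to bound the errors.

For $M$, turn the ray to $\arg z=\pi+\phi$, where $\phi=\arg(-p)$. This ray passes through the saddle point $p/u_k$. With $\gamma=\re(t_k-p)$, the error from $|z|\ge1$ is at most
\[
C\,e^{-(\pi+\phi)\im(t_k-p)}\,\Gamma(\gamma-1)\,(u_k\cos\phi)^{1-\gamma}=O(|\tilde D_k/p|).
\]
The part $|z|\le1$ contributes $O(e^{C|p|})$, which is negligible compared with $\tilde D_k/p$.

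For $\Psi$, use the circle $z=Re^{\I\theta}$ with $R=|p|/u_k$ and $|\theta|\le\pi$, together with the two rays $\arg z=\pm\pi$. On the circle,
\[
|e^{u_kz}z^{-p}|=R^{-\re p}\exp(|p|\cos\theta+\theta\im p).
\]
On the arc $|\theta|\le\pi/3$ this has a nondegenerate maximum at $\theta=\arg p$. So the model integrand has absolute integral $O(|D_k|)$ there, and \eqref{eq:asym} bounds the error from the arc by $O(|D_k/p|)$.

On the rest of the contour, both the model and column $k$ of $F_0$ are $O(|z|^Ce^{u_k\max(\re z,0)})$. For $\arg z<0$ this follows from $F_0=F_{-1}U$, because $U$ is upper triangular. The contribution is at most $|p|^CR^{-\re p}e^{|p|/2+\pi|\im p|}$. This is exponentially smaller than $D_k$, since $\frac12+\frac\pi{10}<\cos\frac1{10}$.
\end{proof}

\subsection{The Gauss decomposition}\label{ssec:RH}

The leading principal minors of $P$ are the $\Delta_k$. Write $P=P_-P_0P_+$, where $P_-$ and $P_+$ are lower and upper unitriangular and $P_0=\diag(\Delta_k/\Delta_{k-1})$. By \eqref{eq:refl} and \eqref{eq:conn}, we can define
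\begin{equation}\label{eq:Y}
Y=\Psi P_+^{-1}D^{-1}=MP_-\tilde D^{-1}.
\end{equation}
Let $\Omega$ be the complement of small disjoint discs of equal radius around the points of $\bigcup_{k,i}(a^{(k)}_i+\Z)$.

\begin{pro}\label{pro:RH}
The meromorphic matrix $Y$ has the following properties.
\begin{enumerate}
\item $Y=1+O(1/p)$ as $p\to\infty$ in $\Omega$.
\item For every $p_0\in\C$, the matrix $Y(p)\prod_x\big(1+\frac{w_x}{p-p_0}E_x\big)$ is holomorphic at $p_0$. The product is over the sites at $p_0$.
\end{enumerate}
\end{pro}

Sites at the same position have levels which differ by at least two. So the matrices $E_x$ in (2) involve disjoint pairs of indices.

\begin{proof}
(1) The factors $P_\pm$ are rational in $e^{2\pi\I p}$. They are regular at $0$ and $\infty$ in this variable, because every $T^{(k)}$ is invertible. Hence $P_\pm$ and their inverses are bounded on $\Omega$.

For $|\arg p|\le\frac1{10}$ and $j<k$, the ratio $D_j/D_k=O(|p|^C(u_j/u_k)^{\re p})$ is exponentially small. So $DP_+^{-1}D^{-1}-1$ is exponentially small in this part of $\Omega$. In the same way, $\tilde DP_-\tilde D^{-1}-1$ is exponentially small in $\Omega$ for $|\arg(-p)|\le\frac1{10}$. Lemma \ref{lem:saddle} now gives (1) in both sectors.

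For large $|\im p|$, the first expression in \eqref{eq:Y} is holomorphic and bounded by $e^{C|p|\log|p|}$. The two remaining sectors have opening less than $\pi$. The Phragm\'en-Lindel\"of principle, applied to $p(Y-1)$, gives (1) there too.

(2) Let $I$ be the set of $k$ with $\Delta_k(p_0)=0$. By admissibility these zeros are simple, and $I$ contains no two consecutive integers. Divide $\{1,\dots,n\}$ into the blocks $\{k,k+1\}$ for $k\in I\setminus\{n\}$, and singletons. The corresponding block Gauss decomposition $P=P'_-QP'_+$ is holomorphic near $p_0$. All blocks of $Q$ are invertible at $p_0$, except for $\{n\}$ when $n\in I$.

Write $Q=Q_-P_0Q_+$ for the Gauss decomposition of $Q$. Then
\[
Y=\Psi\,(P'_+)^{-1}\cdot Q_+^{-1}D^{-1}.
\]
The first factor is holomorphic and the second is block diagonal, so we can treat one block at a time.

On a singleton $\{k\}$ with $k\notin I$, the function $D_k$ is holomorphic and nonzero. Suppose that $n\in I$, so that $p_0=a^{(n)}_i+r$. If $r\ge0$, then $D_n$ is again holomorphic and nonzero. If $r<0$, then $M$ and $1/\tilde D_n$ are holomorphic, and so is $Ye_n=Me_n/\tilde D_n$.

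Now take a block $\{k,k+1\}$, with its site $x=(k,i,r)$ at $p_0$. Denote the entries of this block of $Q$ by $Q_{11},Q_{12},Q_{21},Q_{22}$, and its determinant by $\delta$. Then $Q_{11}=\Delta_k/\Delta_{k-1}$ and $\delta=\Delta_{k+1}/\Delta_{k-1}$. The block is a Schur complement in $P^{(k+1)}$, so at $p_0$ the bracket in \eqref{eq:s} equals $-Q_{12}/\delta$. The identity $1-e^{2\pi\I y}=-2\I e^{\pi\I y}\sin\pi y$ gives
\[
\frac{\Delta_{k+1}(p_0)}{\Delta_k'(p_0)}=-2\pi\I\,e^{\pi\I(a^{(k)}_i-t_{k+1})}\kappa_x .
\]
Combining the last two facts, we obtain
\begin{equation}\label{eq:c}
Q_{12}(p_0)/Q_{11}'(p_0)=c_x .
\end{equation}

If $r\ge0$, then $D$ is holomorphic and invertible on the block, and there
\[
Q_+^{-1}D^{-1}=D^{-1}\Big(1-\frac{Q_{12}}{Q_{11}}\frac{D_k}{D_{k+1}}E_x\Big).
\]
The coefficient of $E_x$ has a simple pole with residue $-w_x$.

If $r<0$, then $\tilde D$ is holomorphic and invertible on the block. By \eqref{eq:refl},
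\[
Q_+^{-1}D^{-1}=2\pi\I\,Q^{-1}Q_-\tilde D^{-1}
=2\pi\I\,Q^{-1}\tilde D^{-1}\Big(1+\frac{Q_{21}Q_{11}}{\delta}\frac{D_{k+1}}{D_k}E_x\Big).
\]
Here $Q_{11}$ has a simple zero, $D_k/D_{k+1}$ has a double zero, and $\delta(p_0)=-Q_{12}(p_0)Q_{21}(p_0)$. By \eqref{eq:c}, the coefficient of $E_x$ again has a simple pole with residue $-w_x$. Since $E_x^2=0$, this proves (2).
\end{proof}

\section{The Fredholm determinant and its expansion}\label{sec:det}

In Section \ref{ssec:fred} we express $\Phi$ through a Fredholm determinant. In Section \ref{ssec:exp} we match its terms with those of \eqref{eq:tau}.

\subsection{Solving the discrete problem}\label{ssec:fred}

For any $(u,a,s)$ as in Theorem \ref{thm:main}, define a kernel on the set of sites by
\[
C(x,y)=\frac1{x-y}\ \text{ if }\alpha(x)=\beta(y),\qquad C(x,y)=0\ \text{ otherwise}.
\]
Admissibility makes its entries bounded. For a finite set $X$ of sites, put $w_X=\prod_{x\in X}w_x$, and let $C_X$ be the restriction of $C$ to $X$.

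For $1\le l,m\le n$, let $J_{lm}(x,y)$ equal $1$ if $\alpha(x)=l$ and $\beta(y)=m$, and $0$ otherwise. This kernel has rank one. So we can define $B_{lm}(X)$ by
\[
\det(C+\xi J_{lm})_X=\det C_X-\xi B_{lm}(X).
\]
Put
\begin{equation}\label{eq:D}
\cD=\sum_Xw_X\det C_X,\qquad \cD_{lm}=\sum_Xw_XB_{lm}(X).
\end{equation}
For $|X|=N$, Hadamard's inequality bounds $\det C_X$ and $B_{lm}(X)$ by $(c(N+1))^{(N+1)/2}$, with $c$ constant. Moreover $\sum_{|X|=N}|w_X|\le(\sum_x|w_x|)^N/N!$. By \eqref{eq:decay}, the sums \eqref{eq:D} converge absolutely and locally uniformly.

Let $W=\diag(w_x)$. The operator $W^{1/2}CW^{1/2}$ has summable entries, so it is trace class on $\ell^2$. Its Fredholm determinant is $\cD$.

\begin{pro}\label{pro:det}
Suppose that $u\in\cU$ is real and that \eqref{eq:ode} has coordinates $(a,s)$. Then $\cD\ne0$, and
\begin{equation}\label{eq:PhiD}
\Phi_{lm}=\Big(1-\frac{u_l}{u_m}\Big)\frac{\cD_{lm}}{\cD}\quad(l\ne m),\qquad
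u_l\frac{\partial\log\cD}{\partial u_l}=u_lH_l-b_l(a).
\end{equation}
\end{pro}

\begin{proof}
By Proposition \ref{pro:RH}, column $\alpha(x)$ of $Y$ is holomorphic at $x$. Call its value $f_x$. The vectors $f_x$ are bounded, by the maximum principle on the discs. The site $x$ contributes $-w_xf_xe_{\beta(x)}^{\top}$ to the residue of $Y$. Liouville's theorem gives
\begin{equation}\label{eq:ML}
Y(p)=1-\sum_y\frac{w_yf_y\,e_{\beta(y)}^{\top}}{p-y},\qquad\text{and hence}\qquad
f_x+\sum_yC(x,y)w_yf_y=e_{\alpha(x)} .
\end{equation}

The function $\det Y$ is entire and tends to $1$, so it equals $1$. Suppose that $\cD=0$. Then there is a bounded sequence $\phi\neq0$ with $\phi+CW\phi=0$. The row vector
\[
v(p)=-\sum_y\frac{w_y\phi_y\,e_{\beta(y)}^\top}{p-y}
\]
has property (2) of Proposition \ref{pro:RH}. So $vY^{-1}$ is entire, and it tends to zero. Thus $v=0$ and $\phi=0$, a contradiction.

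Since the weights decay exponentially, \eqref{eq:ML} gives an expansion $Y=1+Y_1/p+Y_2/p^2+O(p^{-3})$ on vertical lines, with
\[
(Y_1)_{lm}=-\sum_{\beta(y)=m}w_y(f_y)_l .
\]
Replacing $C$ by $C+\xi J_{lm}$ is a perturbation of rank one. By \eqref{eq:ML}, it multiplies the Fredholm determinant by $1-\xi(Y_1)_{lm}$. Therefore
\begin{equation}\label{eq:Y1}
(Y_1)_{lm}=\cD_{lm}/\cD\qquad\text{for all }l,m.
\end{equation}

Next we use the difference equation. Put $h_k(p)=\prod_i(p-a^{(k)}_i)$, so that $h_k/h_{k-1}=p-t_k-b_k/p+O(p^{-2})$. Since $P_+$ is periodic, \eqref{eq:diff} becomes
\[
u\,Y(p-1)\,u^{-1}\diag(h_k/h_{k-1})=(p-\Phi)\,Y(p).
\]
The constant terms give $\Phi=t+Y_1-uY_1u^{-1}$, which is the first formula in \eqref{eq:PhiD}. The diagonal terms of order $1/p$ give
\begin{equation}\label{eq:Yll}
(Y_1)_{ll}=b_l-\sum_{m\ne l}\Phi_{lm}(Y_1)_{ml}=b_l-u_lH_l .
\end{equation}

Finally, in $C_X$, multiply each row with $\alpha(x)=l$ by $e^{\xi x}$, and each column with $\beta(y)=l$ by $e^{-\xi y}$. To first order in $\xi$, this adds $\xi J_{ll}$. Hence
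\[
B_{ll}(X)=-\Big(\sum_{\alpha(x)=l}x-\sum_{\beta(x)=l}x\Big)\det C_X .
\]
If $\det C_X\ne0$, the two sums have equally many terms. By \eqref{eq:w}, the expression in brackets is then $u_l\,\partial\log w_X/\partial u_l$. So $\cD_{ll}=-u_l\,\partial\cD/\partial u_l$. Together with \eqref{eq:Y1} and \eqref{eq:Yll}, this gives the second formula in \eqref{eq:PhiD}.
\end{proof}

\subsection{From sites to partitions}\label{ssec:exp}

Fix a finite set $X$ of sites and a pair $(k,i)$. Start from the set $a^{(k)}_i+\Z_{<0}$. Add the particles of $X$ with label $(k,i)$, and remove its holes with that label. The result can be written uniquely as
\[
\{a^{(k)}_i+\nu^{(k)}_i+(\lambda^{(k)}_i)_j-j:\ j\ge1\},
\]
with an integer $\nu^{(k)}_i$ and a partition $\lambda^{(k)}_i$. This is a bijection between the sets $X$ and the pairs $(\nu,\lambda)$.

Let $X_k$ be the set of sites of level $k$ in $X$, and write $r_x$ for the integer $r$ of a site $x$. Put
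\begin{equation}\label{eq:dl}
d_k=\sum_{x\in X_k}\sigma_x=\sum_i\nu^{(k)}_i,\qquad
\ell_k=\sum_{x\in X_k}\sigma_xr_x=|\lambda^{(k)}|+\sum_i\binom{\nu^{(k)}_i}{2}.
\end{equation}
Note that $\sum_{x\in X}(e_{\alpha(x)}-e_{\beta(x)})=t(\nu)$.

\begin{pro}\label{pro:match}
The following identities hold term by term, with $\Zc$ and $\Zp$ evaluated at $a$:
\[
\Zc\Zp\,\cD=\tau,\qquad \Z�c\Zp\,\cD_{lm}=\sgn(m-l)\,u_m\,\tau_{lm}\quad(l\ne m).
\]
\end{pro}

\begin{proof}
Let $V(X)$ be the product \eqref{eq:V} below, and let $\cZ_\lambda$ be the term of $\cZ$ indexed by $\lambda$. Put
\[
\varphi_k=(e^{\pi\I}q_k)^{\ell_k+\sum_i\nu^{(k)}_ia^{(k)}_i}\,\big(u_k^{-t_k}u_{k+1}^{t_{k+1}}\big)^{d_k}.
\]
Formula \eqref{eq:w} and Lemma \ref{lem:nek} give
\[
w_XV(X)=s^\nu\,\frac{\Zp(a+\nu)\,z_\lambda(a+\nu)}{\Zp(a)}\prod_{k<n}(-1)^{\binom{d_k}2}(-\I)^{d_k}\varphi_k .
\]
The definition of $\Zc$ and \eqref{eq:dl} give
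\[
\frac{\Zc(a+\nu)}{\Zc(a)}\prod_{k<n}(-q_k)^{|\lambda^{(k)}|}=\prod_{k<n}\I^{d_k}q_k^{d_k/2}\varphi_k\cdot\prod_{k\le n}u_k^{-t_k(\nu)^2/2}.
\]
Therefore
\[
\Zc(a)\Zp(a)\,w_XV(X)=s^\nu\cZ_\lambda(a+\nu)\cdot\prod_{k<n}(-1)^{\binom{d_k+1}2}q_k^{-d_k/2}\prod_{k\le n}u_k^{t_k(\nu)^2/2}.
\]
We evaluate the factor after the dot. If $t(\nu)=0$, it is $1$. Suppose that $t(\nu)=e_l-e_m$. For $l<m$, we have $d_k=1$ when $l\le k<m$ and $d_k=0$ otherwise, and the factor is $(-1)^{m-l}u_m$. For $l>m$, we have $d_k=-1$ when $m\le k<l$ and $d_k=0$ otherwise, and the factor is $u_m$. Lemma \ref{lem:cauchy} finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

We prove Theorem \ref{thm:main} in Section \ref{ssec:main}, and its corollaries in Section \ref{ssec:cors}.

\subsection{The inverse Stokes map}\label{ssec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Proposition \ref{pro:match} and the convergence of \eqref{eq:D}. For admissible $a$, the factor $\Zc\Zp$ is finite and nonzero.

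\emph{Real $u$.} Suppose that a system with real $u\in\cU$ has coordinates $(a,s)$. Propositions \ref{pro:det} and \ref{pro:match} give $\tau\ne0$, together with \eqref{eq:Phi} and \eqref{eq:JMU}.

\emph{Complex $u$.} The set $\cU$ is connected. Indeed, it is stable under adding a constant $c\ge0$ to $u$, and for large $c$ it contains the segment from $u+c$ to $\re u+c$.

Suppose that a system at $u^0\in\cU$ has coordinates $(a,s)$. By Theorem \ref{thm:miwa}, its isomonodromic deformation is meromorphic on $\cU$, and it has coordinates $(a,s)$ away from its poles. The real points of $\cU$ are not contained in any proper analytic subset. So, by the real case, $\tau\not\equiv0$, and \eqref{eq:Phi} and \eqref{eq:JMU} hold as identities of meromorphic functions on $\cU$. The $H_l$ are holomorphic at $u^0$, so \eqref{eq:JMU} forces $\tau(u^0)\ne0$. This proves part (3), uniqueness, and the necessity of $\tau\neq0$.

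\emph{Existence.} Some system has coordinates, by Theorem \ref{thm:boalch}. Near it, the map $(u,\Phi)\mapsto(u,a,s)$ is holomorphic, and it is injective by uniqueness. Both sides have dimension $n+n^2$, so the map is open.

The set of all $(u,a,s)$ with $\tau\ne0$ is connected. On this set, define $\Phi$ by $\Phi_{ll}=t_l(a)$ and \eqref{eq:Phi}. It has coordinates $(a,s)$ exactly when $\det(p-\Phi)=h_n(p)$ and its monodromy matrix equals the matrix $T(a,s)$ of Lemma \ref{lem:GT}. These equations are holomorphic in $(u,a,s)$, and we have just seen that they hold on an open subset. Hence they hold everywhere.
\end{proof}

\begin{ex}
For $n=2$, each sum in \eqref{eq:tau} has a single term $\nu$. We have $b_2=\Phi_{12}\Phi_{21}$ and $\Zi=(1-q_1)^{b_2}$. Formula \eqref{eq:Phi} reads
\[
\Phi_{12}=\frac{\I\,e^{\pi\I t_1}\,s^{(1)}_1\,(u_2-u_1)^{t_2-t_1}}{\Gamma(a^{(2)}_1-t_1)\,\Gamma(a^{(2)}_2-t_1)} .
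\]
Substituting \eqref{eq:s}, we recover the classical formula of \cite{BJL}:
\[
U_{12}=\frac{-2\pi\I\,\Phi_{12}\,(u_2-u_1)^{t_1-t_2}}{\Gamma(1+t_1-a^{(2)}_1)\,\Gamma(1+t_1-a^{(2)}_2)} .
\]
\end{ex}

\begin{rmk}
To first order in $\Phi$, one has $T=1-2\pi\I\Phi$. Take a real, skew-symmetric, tridiagonal matrix with nonzero entries next to the diagonal. Its corner spectra interlace strictly, so its small multiples have coordinates. Theorem \ref{thm:main} therefore covers generic skew-symmetric $\Phi$, the case that arises from semisimple Frobenius manifolds \cite{Dub}.
\end{rmk}

\subsection{Consequences}\label{ssec:cors}

\begin{proof}[Proof of Corollary \ref{cor:GW}]
The pattern $a$ is purely imaginary, and it is admissible by \eqref{eq:inter}. The eigenvalues and diagonal entries of $\Phi=\I A/(2\pi\eps)$ are also purely imaginary. By \eqref{eq:T} and \eqref{eq:dict}, they agree with the $a^{(n)}_i$ and the $t_k(a)$ modulo $\Z$, and hence exactly. So the system has coordinates $(a,s)$, and Theorem \ref{thm:main} applies.
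\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Every point of $(0,1)^{n-1}$ comes from a real $u\in\cU$. So Theorem \ref{thm:main}(1) gives absolute convergence of $\Zi$ on the polydisc.

Fix $a$. For each $s$, the function $\tau$ is either identically zero in $u$ or the tau function of an isomonodromic family. In both cases it extends to the universal cover, by Theorem \ref{thm:miwa}. It is jointly holomorphic in $(u,s)$ for $u\in\cU$. Hartogs' lemma \cite[Lemma 2.2.11]{Ho}, applied along chains of polydiscs, shows that the extension is jointly holomorphic everywhere. Its average over $|s^{(k)}_i|=1$ extends $\cZ(a;u)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pos}]
Let $s$ lie on the torus of Lemma \ref{lem:GT}. By Theorem \ref{thm:boalch}, for every real $u\in\cU$ there is an anti-Hermitian $\Phi(u)$ with coordinates $(a,s)$. The numbers $H_l$ and $b_l$ are real. By Proposition \ref{pro:det}, $\cD$ is nonzero and has constant argument on the chamber.

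Since $a$ is imaginary, the term of $\cD$ indexed by $X$ has absolute value proportional to $\prod_kq_k^{\ell_k}$. Here all $\ell_k\ge0$, and some $\ell_k$ is positive for every nonempty $X$ which contributes. By dominated convergence, $\cD\to1$ as all $q_k\to0$. Hence $\cD>0$. The average of $\cD$ over the torus is $\Zi$, which is therefore positive.

The Hamiltonians $H_l$ Poisson commute, so only their explicit dependence on $u$ contributes to their derivatives along the flow. Thus
\[
\frac{\partial^2\log\tau}{\partial u_l\,\partial u_m}=\frac{\Phi_{lm}\Phi_{ml}}{(u_l-u_m)^2}=-\frac{|\Phi_{lm}|^2}{(u_l-u_m)^2}\qquad(l\ne m).
\]
Since $\sum_lH_l=0$, the Hessian of $\log|\tau|$ is
\[
\sum_{l<m}\frac{|\Phi_{lm}|^2}{(u_l-u_m)^2}\,(du_l-du_m)^2\ge0 .
\]
The function $|\cZ|$ is the average of the log-convex functions $|\tau|=|\Zc\Zp|\,\cD$. It is log-convex by H\"older's inequality.
\end{proof}

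\appendix

\section{Cauchy determinants and Nekrasov factors}\label{app}

We use the notation of Section \ref{sec:det}. Both identities below involve the product
\begin{equation}\label{eq:V}
V(X)=\prod_k\ \prod_{\{x,y\}\subset X_k}(x-y)^{2\sigma_x\sigma_y}\prod_{x\in X_k,\ y\in X_{k+1}}(y-x)^{-\sigma_x\sigma_y}.
\end{equation}

\begin{lem}\label{lem:cauchy}
We have $\det C_X=V(X)$ if $t(\nu)=0$, and $\det C_X=0$ otherwise. For $l\ne m$, we have $B_{lm}(X)=0$ unless $t(\nu)=e_l-e_m$. In that case,
\[
B_{lm}(X)=(-1)^{m-l}V(X)\ \text{ if }l<m,\qquad B_{lm}(X)=-V(X)\ \text{ if }l>m.
\]
\end{lem}

\begin{proof}
The number $B_{lm}(X)$ is the determinant of $C_X$ bordered by one extra index $*$. The new entries are $C(*,y)=1$ for $\beta(y)=m$ and $C(x,*)=1$ for $\alpha(x)=l$, and all other new entries vanish.

Group the rows by $\alpha$ and the columns by $\beta$. Both matrices split into $n$ Cauchy blocks. In the bordered matrix, block $m$ has an extra row of ones and block $l$ has an extra column of ones. All blocks are square exactly under the stated condition on $t(\nu)$.

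By Cauchy's formula and its limiting case with a row or column of ones, each determinant is then a product of powers of the differences $x-y$, up to sign. The exponent of $x-y$ is the scalar product of $e_{\alpha(x)}-e_{\beta(x)}$ and $e_{\alpha(y)}-e_{\beta(y)}$. So each determinant is $\pm V(X)$, as a rational function of the positions.

To find the sign, suppose that some level contains a particle $x$ and a hole $y$, and let $x\to y$. The double pole of the determinant comes from the permutations containing the transposition $(x\,y)$. Since $-C(x,y)C(y,x)=(x-y)^{-2}$, its coefficient is the determinant for $X\setminus\{x,y\}$. Likewise, the double pole of $V(X)$ has coefficient $V(X\setminus\{x,y\})$. So removing the pair does not change the sign.

This reduces $\det C_X$ to the empty set. It reduces $B_{lm}(X)$ to a set with one site $x_k$ at each level $\min(l,m)\le k<\max(l,m)$. Then only one permutation contributes, a cycle of sign $(-1)^{m-l}$. For $l<m$ the sites are particles, and the product of the entries is $\prod(x_{k+1}-x_k)^{-1}=V(X)$. For $l>m$ they are holes, and the product is $\prod(x_k-x_{k+1})^{-1}=(-1)^{l-m-1}V(X)$.
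\end{proof}

\begin{lem}\label{lem:nek}
For every $X$,
\[
\frac{\Zp(a+\nu)\,z_\lambda(a+\nu)}{\Zp(a)}=V(X)\prod_k(-1)^{\binom{d_k}{2}+\ell_k}\prod_{x\in X}(\kappa_x\rho_x)^{\sigma_x}.
\]
\end{lem}

\begin{proof}
We work with the group ring $R=\Z[\C]$, where $[x][y]=[x+y]$ and $[x]^*=[-x]$, and we invert $\varpi=1-[-1]$. Let $\omega$ be an auxiliary variable. Define a homomorphism $\mathsf e$ from the additive group $\varpi^{-2}R$ to the multiplicative group of nonzero meromorphic functions of $\omega$ by $\mathsf e([x]/\varpi^2)=G(\omega+x+2)$. Then
\[
\mathsf e([x]/\varpi)=\Gamma(\omega+x+1),\qquad \mathsf e([x])=\omega+x .
\]
For a partition $\mu$, put $\chi(x,\mu)=\sum_{j\ge1}[x+\mu_j-j]$, summing the tail as a geometric series. Thus $\chi(x,\varnothing)=[x-1]/\varpi$ and $\chi(x,\varnothing)^*=-[-x]/\varpi$. The arm-leg identity \cite[Theorem 2.11]{NY}, specialized to the self-dual case, states that
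\[
-\chi(x,\lambda)\chi(y,\mu)^*=[x-y]\Big(\frac{[-1]}{\varpi^2}+\sum_{\square\in\lambda}[A_\lambda+L_\mu+1]+\sum_{\square\in\mu}[-A_\mu-L_\lambda-1]\Big).
\]
Its image under $\mathsf e$ is $G(1+\omega+x-y)\,N_{\lambda\mu}(\omega+x-y)$.

Let $\chi_k=\sum_i\chi(a^{(k)}_i+\nu^{(k)}_i,\lambda^{(k)}_i)$ and $\mathsf E(X)=\mathsf e\big(\sum_{k<n}(\chi_k-\chi_{k+1})\chi_k^*\big)$. Then the left side of the lemma is the limit of $\mathsf E(X)/\mathsf E(\varnothing)$ as $\omega\to0$.

On the other hand, $\chi_k=\sum_i\chi(a^{(k)}_i,\varnothing)+\sum_{x\in X_k}\sigma_x[x]$. Expanding the products in this form gives
\begin{multline*}
\frac{\mathsf E(X)}{\mathsf E(\varnothing)}=\prod_k\ \prod_{x\in X_k}\omega\left(\frac{g_{k-1}(x+\omega)\,\tilde g_k(x-\omega)}{g_k(x+\omega)\,\tilde g_{k+1}(x-\omega)}\right)^{\sigma_x}\\
\times\prod_k\ \prod_{\substack{x,y\in X_k\\ x\ne y}}(\omega+x-y)^{\sigma_x\sigma_y}\prod_{\substack{x\in X_k\\ y\in X_{k+1}}}(\omega+y-x)^{-\sigma_x\sigma_y}.
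\end{multline*}
The second line tends to $V(X)\prod_k(-1)^{\binom{|X_k|}{2}}$.

In the first line, consider a site $x=(k,i,r)$. The two gamma functions attached to $a^{(k)}_i$ itself give
\[
\omega\left(\frac{\Gamma(\omega-r)}{\Gamma(1+\omega+r)}\right)^{\sigma_x}\longrightarrow
\begin{cases}(-1)^r/(r!)^2,& r\ge0,\\ -(-1)^r/((-r-1)!)^2,& r<0.\end{cases}
\]
Apply the reflection formula to the other $2k$ factors of $\tilde g_k$ and $\tilde g_{k+1}$. Their sines combine into $\kappa_x$, and their $2k$ signs $(-1)^r$ cancel. So the factor of $x$ tends to $\sigma_x(-1)^r(\kappa_x\rho_x)^{\sigma_x}$.

The signs $(-1)^r$ at level $k$ multiply to $(-1)^{\ell_k}$. If $X_k$ has $j$ holes, then $|X_k|=d_k+2j$, and $\binom{d_k+2j}{2}+j\equiv\binom{d_k}{2}\pmod 2$. This accounts for the remaining signs.
\end{proof}

\end{document}
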